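\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{quest}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\eps}{\varepsilon}

\title[Minimal Growth Rigidity]{Hyperbolicity from minimal growth and rigidity of Anosov automorphisms among all diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a totally irreducible Anosov automorphism of $\TT^d$ is, up to smooth conjugacy, the only volume preserving diffeomorphism in its homotopy class whose derivative grows as slowly as cohomology allows. No hyperbolicity is assumed of the diffeomorphism, and an example shows that periodic data cannot detect the automorphism in this generality. The main step works on any closed manifold: a volume preserving $C^\infty$ diffeomorphism is Anosov if its entropy equals the largest growth rate of the exterior powers of its derivative, and this rate occurs in only one degree.
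\end{abstract}

\maketitle

\section{Introduction}

A diffeomorphism of a closed manifold is \emph{Anosov} when the tangent bundle is the sum of a uniformly contracted and a uniformly expanded invariant subbundle. The basic examples are the \emph{Anosov automorphisms} of the torus $\TT^d$, which are induced by matrices $L\in\GL(d,\Z)$ with no eigenvalue on the unit circle. A central problem in smooth rigidity is to recognize these maps after a nonlinear change of coordinates.

The classical invariant comes from periodic orbits. A diffeomorphism $f$ homotopic to $L$ has the \emph{same periodic data} as $L$ if $D_pf^n$ is conjugate to $L^n$ whenever $f^n(p)=p$. DeWitt and Gogolev \cite{DG} took the study of this condition out of the perturbative regime, and their program was completed by Kalinin, Sadovskaya and Wang \cite{KSW} and by Wang \cite{Wang}. The outcome is that if the characteristic polynomial of $L$ is irreducible over $\mathbb Q$, then every $C^\infty$ Anosov diffeomorphism with the same periodic data as $L$ is $C^\infty$ conjugate to $L$.

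These theorems are global only inside the class of Anosov diffeomorphisms. In this paper we recognize $L$ among \emph{all} the diffeomorphisms homotopic to it. For a diffeomorphism $f$ of a closed manifold of dimension $d$ and $0\le k\le d$, put
\[
\chi_k(f)=\lim_{n\to\infty}\frac1n\log\max_x\|\Lambda^kD_xf^n\|.
\]
Thus $\chi_0(f)=0$, and $\chi_1(f)$ is the growth rate of the Lipschitz constant of $f^n$. The action on cohomology forces $\chi_k(f)\ge\chi_k(L)$ for every $f$ homotopic to $L$. Our first result describes the case of equality. We call $L$ \emph{totally irreducible} if each $L^n$, $n\ge1$, has irreducible characteristic polynomial.

\begin{theorem}\label{thm:torus}
Let $L$ be an Anosov automorphism of $\TT^d$ and let $f$ be a $C^2$ diffeomorphism homotopic to $L$. Suppose that
\[
\chi_k(f)=\chi_k(L)\ \text{ for }1\le k\le d,\qquad\text{and}\qquad\chi_d(f^{-1})=0.
\]
Then $f$ is Anosov, and all of its ergodic measures have the Lyapunov exponents of $L$. If $L$ is totally irreducible, then $f$ is $C^{1+\textup{H\"older}}$ conjugate to $L$, and the conjugacy is $C^\infty$ when $f$ is $C^\infty$.
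\end{theorem}

\noindent The hypotheses are plainly necessary for a $C^1$ conjugacy, and the condition on $f^{-1}$ is automatic if $f$ preserves a volume. Some irreducibility is needed for the last conclusion because of the examples of de la Llave \cite{dlL}.

Note that the theorem only assumes upper bounds on derivatives. It assumes no splitting, no conjugacy, and nothing about the Lyapunov exponents being nonzero. One might hope to use periodic data in place of growth rates, but this is not possible.

\begin{proposition}\label{prop:example}
There is a totally irreducible Anosov automorphism $L$ of $\TT^4$ and a $C^\infty$ diffeomorphism homotopic to $L$ that has the same periodic data as $L$ and is not Anosov.
\end{proposition}

The main difficulty in Theorem \ref{thm:torus} is to produce uniform hyperbolicity. We find it on the orbits along which the derivative grows fastest. For an ergodic measure $\nu$ with Lyapunov exponents $\lambda_1(\nu)\ge\cdots\ge\lambda_d(\nu)$, write $s_k(\nu)=\lambda_1(\nu)+\cdots+\lambda_k(\nu)$. Then $\chi_k=\max_\nu s_k(\nu)$. An ergodic measure that attains this maximum is called \emph{$k$-maximizing}, and the \emph{Mather set} $\mc M_k$ is the closure of the union of the supports of these measures. Our main technical result is the following.

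\begin{theorem}\label{thm:mather}
Let $f$ be a $C^2$ diffeomorphism of a closed $d$-manifold, and let $0<k<d$. Suppose that $\chi_{k-1}(f)<\chi_k(f)$ and $\chi_{k+1}(f)<\chi_k(f)$. Then $\mc M_k$ is a uniformly hyperbolic set with $k$-dimensional unstable bundle, and there is $C$ such that
\[
C^{-1}e^{n\chi_k}\le\|\Lambda^kD_xf^n\|\le Ce^{n\chi_k}\quad\text{for all }x\in\mc M_k,\ n\ge0.
\]
\end{theorem}

The same definitions make sense for linear cocycles, and the same proof gives a version for them, which we also need.

\begin{theorem}\label{thm:cocycle}
Let $A$ be a H\"older cocycle of rank $d$ over an invertible subshift of finite type or an Anosov diffeomorphism, and let $0<k<d$. Suppose that $\chi_{k-1}+\chi_{k+1}<2\chi_k$. Then $A$ has a dominated splitting of index $k$ over $\mc M_k$, and there is $C$ such that $C^{-1}e^{n\chi_k}\le\|\Lambda^kA^n(x)\|\le Ce^{n\chi_k}$ for all $x\in\mc M_k$ and $n\ge0$.
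\end{theorem}

\subsection{Applications to arbitrary manifolds}

Theorem \ref{thm:mather} does not depend on the topology of the torus. Every smooth diffeomorphism satisfies
\begin{equation}\label{eqn:entropy_bound}
\htop(f)\le\max_k\chi_k(f)
\end{equation}
by \cite{SS} or \cite{Ruelle}, and we can describe when this bound is attained. All manifolds in this paper are connected.

\begin{theorem}\label{thm:entropy}
For a volume preserving $C^\infty$ diffeomorphism $f$ of a closed manifold, the following are equivalent:
\begin{enumerate}
\item equality holds in \eqref{eqn:entropy_bound}, and the maximum is attained at exactly one $k$;
\item $f$ is Anosov, and volume is its measure of maximal entropy.
\end{enumerate}
\end{theorem}

\noindent The product of an Anosov automorphism with a circle rotation shows that uniqueness of the degree cannot be omitted. The theorem contains the equality case of a bound in the style of Kushnirenko \cite{Kush}, which involves only Lipschitz constants.

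\begin{corollary}\label{cor:lipschitz}
Let $f$ be a volume preserving $C^\infty$ diffeomorphism of a closed $d$-manifold, and let $\chi=\max\{\chi_1(f),\chi_1(f^{-1})\}$. Then $\htop(f)\le d\chi/2$. If $\htop(f)=d\chi/2>0$, then $f$ is Anosov and is topologically conjugate to an affine automorphism of an infranilmanifold.
\end{corollary}

Next, write $\rho_k(f)$ for the logarithm of the spectral radius of $f^*$ on $H^k(M;\R)$. One always has $\rho_k(f)\le\chi_k(f)$.

\begin{theorem}\label{thm:homology}
Let $f$ be a volume preserving $C^\infty$ diffeomorphism of a closed oriented manifold. Suppose that $\chi_k(f)=\rho_k(f)$ for all $k$, and that the largest of these numbers occurs in exactly one degree. Then $f$ is Anosov, and $\lambda_k(\nu)=\rho_k(f)-\rho_{k-1}(f)$ for every ergodic measure $\nu$ and $1\le k\le d$.
\end{theorem}

\subsection{Applications to periodic data rigidity}

When $f$ is known to be Anosov, the growth rates can be read from periodic orbits. This lets us replace the conjugacy of return maps by a family of inequalities.

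\begin{corollary}\label{cor:inequality}
Let $L$ be a totally irreducible Anosov automorphism of $\TT^d$, and let $f$ be a $C^\infty$ Anosov diffeomorphism homotopic to $L$. Suppose that whenever $f^n(p)=p$ and $1\le k\le d$, the spectral radius of $\Lambda^kD_pf^n$ is at most that of $\Lambda^kL^n$. Then $f$ is $C^\infty$ conjugate to $L$.
\end{corollary}

\subsection{Relationship to prior work}

Periodic data rigidity of automorphisms is due to de la Llave, Marco and Moriy\'on in dimension two; see \cite{dlL}. Global results in higher dimensions appear in \cite{DG,KS26,Wang}, and $C^\infty$ regularity of the conjugacy in \cite{KSW}. We do not reprove any of this: the last step in the proof of Theorem \ref{thm:torus} is an application of \cite{Wang} and \cite{KSW}. If no three eigenvalues of $L$ have the same modulus, then \cite[Prop.~1.6]{DG} may be used in place of the preprint \cite{Wang}. Rigidity under a hypothesis on Lyapunov exponents was proved for volume preserving perturbations of $L$ by Saghin and Yang \cite{SY} and by Gogolev, Kalinin and Sadovskaya \cite{GKS}. In all of these papers $f$ is assumed to be Anosov, to be close to $L$ or partially hyperbolic, or to be conjugate to $L$.

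Kawan \cite{Kawan} studied equality in \eqref{eqn:entropy_bound} within the class of Anosov diffeomorphisms. The new content of Theorem \ref{thm:entropy} is that equality creates the hyperbolicity. In a related direction, Zang \cite{Zang} relates averaged growth rates of the derivative to SRB measures of maximal entropy. A loose analogue in complex dynamics is the Kummer rigidity theorem of Cantat and Dupont \cite{CD}.

Theorem \ref{thm:cocycle} contains \cite[Thm.~1.2]{DG}, because constant periodic data over a transitive subshift make $\mc M_k$ the whole space. Dominated splittings over Mather sets were obtained earlier by Morris \cite{Morris10,Morris13} for products of matrices and by Bochi and Garibaldi \cite{BGa} for cocycles with an extremal norm, which they construct under strong fiber bunching. In rank one, the underlying idea is the subordination principle of Bousch \cite{Bousch}. We use neither bunching nor an extremal norm, and in Theorem \ref{thm:mather} the base has no shadowing property to begin with.

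\subsection{Remarks on the proof}

Along a typical orbit of a $k$-maximizing measure, we record by how much the growth of the fastest $k$-plane falls short of $\chi_k$. Since the growth of $\Lambda^{k-1}$ and $\Lambda^{k+1}$ is bounded uniformly, this single \emph{deficit} controls all of the constants of Pesin theory. Call a time good if the deficit has small average on every interval around it. A closing argument in the manner of Katok \cite{Katok} and Kalinin \cite{Kalinin} shows that the total deficit between two good times is bounded. On the other hand, a covering argument shows that a run of bad times has deficit proportional to its length. So runs of bad times have bounded length, which is uniform hyperbolicity.

To apply this we need a maximizing measure with full support. Entropy supplies one for the top degree, and cohomology then shows that the same measure is maximizing in all other degrees.

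\section{Preliminaries}

We fix notation and collect the results that we quote. The letter $C$ denotes a constant that may change from line to line, and $a\asymp b$ means $C^{-1}b\le a\le Cb$.

\subsection{Cocycles and growth rates}

Let $T$ be a homeomorphism of a compact metric space $X$. A \emph{cocycle} is an automorphism $A$ of a vector bundle over $X$ that covers $T$. We write $A^n(x)$ for its iterates, $\sigma_1\ge\sigma_2\ge\cdots$ for singular values, and $S_n\psi=\sum_{j=0}^{n-1}\psi\circ T^j$. An invariant continuous splitting $E\oplus F$ with $\dim E=k$ is \emph{dominated of index $k$} if $\|A^n|_F\|\,\|(A^n|_E)^{-1}\|$ decays exponentially and uniformly. By \cite[Thm.~A]{BG}, such a splitting exists over a compact invariant set if and only if $\sigma_{k+1}(A^n)/\sigma_k(A^n)$ decays exponentially and uniformly there. Dominated splittings of the derivative of a $C^2$ diffeomorphism are H\"older.

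For the formula $\chi_k=\max_\nu s_k(\nu)$, see \cite[Appendix~A]{Morris13}. By the definition of $\chi_j$, for each $\eps>0$ there is $C_\eps$ such that
\begin{equation}\label{eqn:uniform}
\|\Lambda^jA^n(x)\|\le C_\eps e^{n(\chi_j+\eps)}\quad\text{for all }x,\ j\text{ and }n\ge0.
\end{equation}
For a H\"older cocycle over a transitive Anosov diffeomorphism, $\chi_k$ is the supremum of $s_k$ over periodic orbits \cite[Thm.~1.3]{Kalinin}.

We use the recurrence theorem of Atkinson \cite{Atk} in the following form.

\begin{theorem}\label{thm:atkinson}
Let $\mu$ be ergodic, let $\varphi\in L^1(\mu)$ have integral zero, and let $U$ be measurable. For $\mu$-almost every $x\in U$ there are infinitely many $m\ge1$ with $T^mx\in U$ and $|S_m\varphi(x)|<1$.
\end{theorem}

\subsection{Entropy and cohomology}

Let $f$ be a $C^2$ diffeomorphism of a closed manifold $M$, and let $\mu$ be ergodic. Ruelle's inequality \cite{Ruelle} says that $h(\mu)\le\max_ks_k(\mu)$. If equality holds, then $\mu$ is an SRB measure: its conditional measures on unstable manifolds have positive densities \cite{LY}. In particular, $\supp\mu$ then contains the unstable manifold of almost every point. If $f$ is $C^\infty$, then it has an ergodic measure of maximal entropy \cite{Newhouse}, and $\htop(f)\ge\max_k\rho_k(f)$ \cite{Yomdin}.

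Suppose that $M$ is oriented. For closed forms $\omega$ and $\omega'$ of degrees $k$ and $d-k$, the integral of $(f^n)^*\omega\wedge\omega'$ is at most $C\int\|\Lambda^kDf^n\|\,d\!\vol$ in absolute value. So Poincar\'e duality gives
\begin{equation}\label{eqn:cohomology}
\rho_k(f)\le\limsup_{n\to\infty}\frac1n\log\int\|\Lambda^kDf^n\|\,d\!\vol\le\chi_k(f).
\end{equation}
If $f$ is homotopic to a toral automorphism $L$, then $\rho_k(f)=\chi_k(L)$.

\subsection{Anosov diffeomorphisms}

We use the basic theory from \cite{Bowen,KH}. In particular, Anosov diffeomorphisms of tori are transitive. A transitive $C^2$ Anosov diffeomorphism has a unique SRB measure $m$, which has full support. It satisfies a large deviation bound \cite{Young}: if $\psi$ is continuous and $t>\int\psi\,dm$, then there is $\kappa>0$ such that
\begin{equation}\label{eqn:deviations}
\vol\{S_n\psi\ge nt\}\le Ce^{-\kappa n}.
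\end{equation}

\begin{theorem}[{\cite[Thms.~3.3, 3.9 and Cor.~3.8]{KS13}}]\label{thm:KS}
Let $B$ be a H\"older cocycle over a transitive $C^2$ Anosov diffeomorphism, and suppose that all its periodic exponents are zero.
\begin{enumerate}
\item There are an invariant flag of H\"older subbundles and H\"older metrics on its successive quotients for which the quotient cocycles are isometric.
\item An invariant subbundle that is measurable for the measure of maximal entropy agrees almost everywhere with a continuous one.
\end{enumerate}
\end{theorem}

\noindent In \cite{KS13} the quotients are isometric after multiplication by a positive H\"older function. Here that function is removed by the Liv\v{s}ic theorem.

\begin{theorem}[{\cite[Thm.~1.2]{Wang}, \cite[Thm.~1.1]{KSW}}]\label{thm:wang}
Let $L$ be an irreducible Anosov automorphism of $\TT^d$. A $C^2$ Anosov diffeomorphism $f$ that is homotopic to $L$ and has the same periodic data is $C^{1+\textup{H\"older}}$ conjugate to $L$. If $f$ is $C^\infty$, then so is the conjugacy.
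\end{theorem}

\section{Proof of the existence of a splitting over the Mather set}

We prove Theorems \ref{thm:mather} and \ref{thm:cocycle} together. In the \emph{smooth case} $T=f$ and $A=Df$. In the \emph{cocycle case} $T$ is a subshift of finite type or an Anosov diffeomorphism. Let $\beta\in(0,1]$ be a H\"older exponent of $A$, with $\beta=1$ in the smooth case.

Fix a finite cover of $X$ by trivializing open sets; in the smooth case use coordinate charts. Assign to each point, in a Borel way, one of these sets that contains a ball of a fixed radius around it. This identifies every fiber with Euclidean $\R^d$, and changes norms only by a bounded factor.

Put $b^+=\chi_k-\chi_{k-1}$ and $b^-=\chi_{k+1}-\chi_k$. By hypothesis $b^+>b^-$, and in the smooth case $b^+>0>b^-$. Choose
\[
b^+>a^+>a^->b^-,
\]
with $a^+>0>a^-$ in the smooth case. In the smooth case let $c=\frac12\min\{a^+,-a^-\}$. In the cocycle case let $c>0$ be a rate of exponential shadowing for $T$. Finally, fix $\eta>0$ and $\eps$ with
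\begin{equation}\label{eqn:constants}
3\eta<\min\{b^+-a^+,\ a^--b^-\},\qquad 5\eta<c\beta,\qquad\eps=\eta/4.
\end{equation}
No constant in this section depends on the choice of a maximizing measure.

\subsection{The deficit and good points}

If $\mu$ is $k$-maximizing, then $\lambda_k(\mu)\ge b^+>b^-\ge\lambda_{k+1}(\mu)$. So there is an invariant Borel set $X_0$, of full measure for each such $\mu$, on which the Oseledets spaces of the $k$ largest exponents span an invariant Borel field of $k$-planes $E$. In the decomposition $E\oplus E^\perp$ write
\[
A=\begin{pmatrix}P&W\\0&Q\end{pmatrix}.
\]

Define a norm on the $k$th exterior power by
\[
|w|_x=\sup_{n\ge0}e^{-n(\chi_k+\eps)}\|\Lambda^kA^n(x)w\|.
\]
By \eqref{eqn:uniform} it is uniformly equivalent to the original norm, and one step of the cocycle expands it by at most $e^{\chi_k+\eps}$. For $x\in X_0$ and $0\ne w\in\Lambda^kE(x)$, define the \emph{deficit}
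\[
D(x)=\chi_k+\eps-\log\frac{|\Lambda^kA(x)w|_{Tx}}{|w|_x},
\]
and put $\varphi=\eps-D$. The function $D$ is bounded and nonnegative, and
\begin{equation}\label{eqn:det}
|\det P^n(x)|\asymp e^{n\chi_k+S_n\varphi(x)}.
\end{equation}
In particular, $\int\varphi\,d\mu=0$ and $\int D\,d\mu=\eps$ for every $k$-maximizing $\mu$.

The deficit controls both diagonal blocks. Indeed,
\[
\|(P^n)^{-1}\|=\frac{\|\Lambda^{k-1}P^n\|}{|\det P^n|}\qquad\text{and}\qquad\|Q^n\|\le\frac{\|\Lambda^{k+1}A^n\|}{|\det P^n|},
\]
so \eqref{eqn:uniform} and \eqref{eqn:det} give
\begin{equation}\label{eqn:blocks}
\|P^n(x)^{-1}\|\le Ce^{-nb^++S_nD(x)},\qquad\|Q^n(x)\|\le Ce^{nb^-+S_nD(x)}.
\end{equation}

A finite interval $I\subset\Z$ is \emph{heavy} for $x\in X_0$ if $\sum_{j\in I}D(T^jx)>\eta|I|$. We call $x$ \emph{good} if no heavy interval contains $0$, and we write $G$ for the set of good points. Thus $T^ix$ is good exactly when no heavy interval for $x$ contains $i$.

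\begin{lemma}\label{lem:cover}
Every $k$-maximizing measure gives $G$ positive measure. If $x\in G$ and $n\ge1$ is its first return time to $G$, then $S_nD(x)\ge\eta(n-1)/2$.
\end{lemma}

\begin{proof}
Suppose that $J$ is a finite union of heavy intervals. In a minimal subcover of $J$ by these intervals, no integer lies in three of them. Hence
\begin{equation}\label{eqn:cover}
\sum_{j\in J}D(T^jx)\ge\eta|J|/2.
\end{equation}
If $\mu(G)=0$, then for almost every $x$ each integer lies in a heavy interval. So each $[-n,n]$ lies in an interval $J$ that satisfies \eqref{eqn:cover}. The ergodic theorem then gives $\eps=\int D\,d\mu\ge\eta/2$, contrary to \eqref{eqn:constants}.

For the second claim, each of $1,\dots,n-1$ lies in a heavy interval, and such an interval contains neither $0$ nor $n$. So \eqref{eqn:cover} applies to $J=[1,n-1]$.
\end{proof}

\subsection{Lyapunov charts}

We now build the usual Lyapunov charts. The point is that their distortion is bounded in terms of the distance to a good time.

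\begin{lemma}\label{lem:charts}
On the union of the orbits of good points there is a Borel map $\Phi$ into $\GL(d,\R)$ with the following properties.
\begin{enumerate}
\item $\Phi(y)$ sends $\R^k\times\{0\}$ to $E(y)$, and the matrix $B(y)=\Phi(Ty)^{-1}A(y)\Phi(y)$ is block diagonal on $\R^k\times\R^{d-k}$. Its blocks satisfy $\|B^+(y)^{-1}\|\le e^{-a^+}$ and $\|B^-(y)\|\le e^{a^-}$.
\item $\|\Phi\|\le\sqrt2$, and $\|\Phi(T^ix)^{-1}\|\le Ce^{5\eta|i|}$ for $x\in G$ and $i\in\Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y=T^ix$ with $x\in G$. Since $D\ge0$ and intervals that contain $0$ are not heavy for $x$, both $S_nD(y)$ and $S_nD(T^{-n}y)$ are at most $\eta(n+|i|+1)$. By \eqref{eqn:blocks}, the series
\[
Z(y)=-\sum_{n\ge0}P^{n+1}(y)^{-1}\,W(T^ny)\,Q^n(y)
\]
converges and $\|Z(y)\|\le Ce^{2\eta|i|}$. It satisfies $Z(Ty)Q(y)=P(y)Z(y)+W(y)$. So the graph $F(y)$ of $Z(y)\colon E(y)^\perp\to E(y)$ is an invariant complement to $E(y)$, and the projections of the splitting $E(y)\oplus F(y)$ have norm at most $Ce^{2\eta|i|}$. From \eqref{eqn:blocks} and the bound on $Z(T^ny)$ we get, for $n\ge0$,
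\[
\|A^{-n}(y)|_E\|\le Ce^{-n(b^+-\eta)+\eta|i|},\qquad\|A^n(y)|_F\|\le Ce^{n(b^-+3\eta)+3\eta|i|}.
\]
For $v\in E(y)$ and $w\in F(y)$, define a Euclidean norm by
\[
(\|v+w\|_y')^2=\sum_{n\ge0}e^{2na^+}\|A^{-n}(y)v\|^2+\sum_{n\ge0}e^{-2na^-}\|A^n(y)w\|^2.
\]
The sums converge by \eqref{eqn:constants}, and $2^{-1/2}\|\cdot\|\le\|\cdot\|'_y\le Ce^{5\eta|i|}\|\cdot\|$. In these norms $A^{-1}|_E$ has norm at most $e^{-a^+}$, and $A|_F$ has norm at most $e^{a^-}$. Let the columns of $\Phi(y)$ be a Borel choice of $\|\cdot\|'_y$-orthonormal bases of $E(y)$ and $F(y)$.
\end{proof}

\subsection{Closing}

The next lemma says that a loop formed by two orbit segments with good endpoints cannot beat the maximal growth rate by more than a constant factor.

\begin{lemma}\label{lem:closing}
There are a constant $K$ and a partition of $G$ into finitely many Borel sets, called cells, with the following property. Let $n,n'\ge1$, and suppose that $x$, $T^nx$, $x'$ and $T^{n'}x'$ are good. If $T^nx$ and $x'$ share a cell, and $T^{n'}x'$ and $x$ share a cell, then
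\[
S_n\varphi(x)+S_{n'}\varphi(x')\le K.
\]
\end{lemma}

\begin{proof}
We will choose $r>0$ small, and then $\tau>0$ small in terms of $r$. The constants $C$ below do not depend on $r$ or $\tau$. By Lemma \ref{lem:charts}, $\Phi(G)$ is relatively compact in $\GL(d,\R)$. Partition $G$ so that on each cell the assigned trivialization is constant, and both the point and the matrix $\Phi$ vary by at most $\tau$.

Let $\ell=n+n'$, and let $(y_j)_{j\in\Z/\ell\Z}$ be the periodic sequence
\[
x,\ Tx,\ \dots,\ T^{n-1}x,\ x',\ Tx',\ \dots,\ T^{n'-1}x'.
\]
Call $0$ and $n$ the \emph{junctions}, and let $m(j)$ be the distance from $j$ to the nearer one. Put $\Phi_j=\Phi(y_j)$ and $B_j=B(y_j)$. Both ends of both segments are good, so
\begin{equation}\label{eqn:phi_j}
\|\Phi_j^{-1}\|\le Ce^{5\eta m(j)}.
\end{equation}
If $j+1$ is not a junction, then $y_{j+1}=Ty_j$. If it is, then $y_{j+1}$ and $Ty_j$ share a cell, and so $\|\Phi_{j+1}^{-1}-\Phi(Ty_j)^{-1}\|\le C\tau$. Consequently, for $z$ near $y_j$,
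\begin{equation}\label{eqn:perturb}
\|\Phi_{j+1}^{-1}A(z)\Phi_j-B_j\|\le Ce^{5\eta m(j)}d(z,y_j)^\beta+C\tau\,\mathbf 1_{\{m(j+1)=0\}}.
\end{equation}
Here $A(z)$ is written in the trivializations assigned to $y_j$ and $y_{j+1}$.

\emph{Step 1. There is a periodic orbit $(p_j)_{j\in\Z/\ell\Z}$ with}
\begin{equation}\label{eqn:shadow}
d(p_j,y_j)\le Cre^{-cm(j)}.
\end{equation}
In the cocycle case this is the exponential shadowing property of $T$, once $\tau$ is small. In the smooth case, give $\R^k\times\R^{d-k}$ the maximum of the two Euclidean norms, and write in coordinates
\[
\Phi_{j+1}^{-1}\big(f(y_j+\Phi_jv)-y_{j+1}\big)=B_jv+R_j(v).
\]
We have $R_j(0)=0$ unless $j+1$ is a junction, in which case $|R_j(0)|\le C\tau$. By \eqref{eqn:perturb} and $5\eta<c$, the Lipschitz constant of $R_j$ on the ball $|v|\le re^{-cm(j)}$ is at most $C(r+\tau)$. On sequences $v=(v_j)$ with the norm $\max_je^{cm(j)}|v_j|$, define
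\[
\Psi(v)_j=\Big((B_j^+)^{-1}\big(v^+_{j+1}-R_j^+(v_j)\big),\ B^-_{j-1}v^-_{j-1}+R^-_{j-1}(v_{j-1})\Big).
\]
Both $(B^+_j)^{-1}$ and $B^-_j$ have norm at most $e^{-2c}$, and $m$ changes by at most $1$ at each step. So on the ball of radius $r$ the map $\Psi$ has Lipschitz constant at most $e^{-c}+C(r+\tau)$, and $\|\Psi(0)\|\le C\tau$. For $r$ small and $\tau$ much smaller, $\Psi$ is a contraction of this ball. Its fixed point satisfies $v_{j+1}=B_jv_j+R_j(v_j)$, so $p_j=y_j+\Phi_jv_j$ is the required orbit.

\emph{Step 2. The return map at $p_0$ has an invariant $k$-plane with large determinant.} Write $\Phi_{j+1}^{-1}A(p_j)\Phi_j=B_j+\Delta_j$. By \eqref{eqn:perturb} and \eqref{eqn:shadow},
\[
\|\Delta_j\|\le C(r^\beta+\tau)\,e^{-(c\beta-5\eta)m(j)}.
\]
So all $\|\Delta_j\|$ are as small as we wish, and their sum is bounded independently of $\ell$.

Let $Y\colon\R^k\to\R^{d-k}$ be linear with $\|Y\|\le1$. The map $B_j+\Delta_j$ sends $(v,Yv)$ to a vector whose first component is $V_jv$, where $\|V_j-B_j^+\|\le2\|\Delta_j\|$. Its second component has norm at most $(e^{a^-}+2\|\Delta_j\|)|v|$. Thus the image of the graph of $Y$ is the graph of a map of norm at most
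\[
\frac{e^{a^-}+2\|\Delta_j\|}{e^{a^+}-2\|\Delta_j\|}\le1.
\]
Since $\|(B_j^+)^{-1}\|\le e^{-a^+}$, we also have $|\det V_j|\ge e^{-C\|\Delta_j\|}|\det B_j^+|$.

By Brouwer's theorem, some such graph is invariant under the product of the $B_j+\Delta_j$ around the cycle. The determinant on this graph is $\prod_j\det V_j$. The matrices $\Phi^{\pm1}$ are bounded at the ends of the two segments, so by \eqref{eqn:det}
\[
\prod_j|\det V_j|\ge C^{-1}\prod_j|\det B_j^+|\ge C^{-1}e^{\ell\chi_k+S_n\varphi(x)+S_{n'}\varphi(x')}.
\]
The left side is the modulus of a product of $k$ eigenvalues of $A^\ell(p_0)$, so it is at most $e^{\ell\chi_k}$. The lemma follows.
\end{proof}

\subsection{Good times have bounded gaps}

\begin{proof}[Proof of Theorems \ref{thm:mather} and \ref{thm:cocycle}]
Say that an ordered pair of cells $(U,V)$ is \emph{linked} if some orbit segment of positive length goes from $U$ to $V$. Fix one such segment for each of the finitely many linked pairs. Using it as the second segment in Lemma \ref{lem:closing}, we obtain $K'>0$ such that
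\begin{equation}\label{eqn:linked}
S_n\varphi(x)\le K'\quad\text{if }x\in U,\ T^nx\in V,\ n\ge1,\text{ and }(V,U)\text{ is linked}.
\end{equation}

Let $\mu$ be $k$-maximizing. Take a $\mu$-typical point $x$ in a cell $U$, and suppose that $T^nx$ lies in a cell $V$, where $n\ge1$. By Theorem \ref{thm:atkinson} there is $m>n$ with $T^mx\in U$ and $|S_m\varphi(x)|<1$. Both $(U,V)$ and $(V,U)$ are then linked. So \eqref{eqn:linked} bounds both $S_n\varphi(x)$ and $S_{m-n}\varphi(T^nx)$ from above, and therefore
\begin{equation}\label{eqn:two_sided}
-K'-1\le S_n\varphi(x)\le K'.
\end{equation}
If $n$ is the first return time of $x$ to $G$, then Lemma \ref{lem:cover} gives
\[
-K'-1\le S_n\varphi(x)\le\eps n-\frac{\eta(n-1)}2=-\frac{\eta n}4+\frac\eta2.
\]
Hence $n\le N$ for a constant $N$ that does not depend on $\mu$.

As $\mu$ is ergodic and $\mu(G)>0$, almost every orbit visits $G$ in both time directions, with gaps at most $N$. For almost every $y$, Lemma \ref{lem:charts} now gives $\|\Phi(y)^{-1}\|\le C$, and \eqref{eqn:two_sided} gives $|S_n\varphi(y)|\le C$ for all $n\ge0$. So $A^n(y)$ differs from the block diagonal matrix $B^n(y)$ by bounded changes of coordinates. Together with \eqref{eqn:det} this yields
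\begin{equation}\label{eqn:singular}
\sigma_k(A^n(y))\ge C^{-1}e^{na^+},\quad\sigma_{k+1}(A^n(y))\le Ce^{na^-},\quad\|\Lambda^kA^n(y)\|\asymp e^{n\chi_k}.
\end{equation}

After changing $C$, we may read these inequalities in a continuous norm on the bundle. They are then closed conditions on $y$, and they hold on a dense subset of $\mc M_k$, so they hold on $\mc M_k$. By \cite[Thm.~A]{BG} there is a dominated splitting $E\oplus F$ of index $k$ over $\mc M_k$. For such a splitting, $\sigma_k(A^n)\asymp\|(A^n|_E)^{-1}\|^{-1}$ and $\sigma_{k+1}(A^n)\asymp\|A^n|_F\|$. In the smooth case $a^+>0>a^-$, so \eqref{eqn:singular} shows that the splitting is hyperbolic.
\end{proof}

\section{Application to diffeomorphisms of minimal growth}

We first show that the Mather set is the whole manifold. We then find the Lyapunov exponents and, on the torus, the periodic eigenvalues.

\subsection{Equality in the entropy bound}

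\begin{proposition}\label{prop:anosov}
Let $f$ be a $C^2$ diffeomorphism of a closed $d$-manifold $M$ with $\chi_d(f^{-1})\le0$. Let $0<u<d$ satisfy $\chi_k(f)<\chi_u(f)$ for all $k\ne u$. Suppose that $\mu$ is ergodic and $h(\mu)\ge\chi_u(f)$. Then $f$ is a transitive Anosov diffeomorphism, $\mu$ is its SRB measure, and $\mc M_u=M$.
\end{proposition}

\begin{proof}
Ruelle's inequality gives $\chi_u\le h(\mu)\le\max_ks_k(\mu)$, while $s_k(\mu)\le\chi_k<\chi_u$ for $k\ne u$. So $h(\mu)=s_u(\mu)=\chi_u$. Thus $\mu$ is both $u$-maximizing and SRB. By Theorem \ref{thm:mather}, the set $\Omega=\supp\mu\subset\mc M_u$ is hyperbolic.

Since $\chi_d(f^{-1})\le0$, the sum of all the exponents of $\mu$ is nonnegative. Hence the sum of the positive exponents of $f^{-1}$ is at most $s_u(\mu)=h(\mu)$. Ruelle's inequality for $f^{-1}$ must then be an equality, so $\mu$ is SRB for $f^{-1}$ as well.

Therefore $\Omega$ contains the stable and unstable manifolds of $\mu$-almost every point. Local stable and unstable manifolds vary continuously on a hyperbolic set, so $\Omega$ contains those of each of its points. For $x\in\Omega$, the union of the discs $W^s_{\rm loc}(y)$ over $y\in W^u_{\rm loc}(x)$ lies in $\Omega$, and it is a neighborhood of $x$ by invariance of domain. So $\Omega$ is open and closed, and $\Omega=M$. Finally, $f$ is transitive because $\mu$ is ergodic and has full support.
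\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
Assume (1), and let $u$ be the degree at which the maximum is attained. As $f$ preserves volume, $\chi_0(f)=\chi_d(f)=\chi_d(f^{-1})=0$, so $0<u<d$. Apply Proposition \ref{prop:anosov} to an ergodic measure of maximal entropy. We find that $f$ is Anosov and that this measure is the SRB measure, which is volume.

Assume (2), and let $u$ be the unstable dimension. The logarithm of the unstable Jacobian is then cohomologous to the constant $\htop(f)$ \cite{Bowen}. So $s_u(\nu)=\htop(f)$ for every ergodic $\nu$. The exponents are bounded away from zero, so $\chi_k<\chi_u=\htop(f)$ for $k\ne u$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lipschitz}]
The exponents of any ergodic measure lie in $[-\chi,\chi]$ and have sum zero. Hence $\chi_k\le\min\{k,d-k\}\chi$, and \eqref{eqn:entropy_bound} gives the inequality. If $\htop(f)=d\chi/2>0$, then $d$ is even, and the maximum of the $\chi_k$ equals $\htop(f)$ and is attained only at $u=d/2$. As in the previous proof, $f$ is Anosov and $s_u(\nu)=u\chi$ for all $\nu$. So every exponent of every ergodic measure is $\pm\chi$. The Mather spectrum of $f$ therefore consists of two circles, and the pinching theorem of Brin and Manning \cite{BM} gives the conjugacy.
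\end{proof}

\subsection{Equality in the cohomological bound}

\begin{proposition}\label{prop:constant}
Let $f$ be a transitive $C^2$ Anosov diffeomorphism of a closed oriented manifold $M$, and suppose that $\chi_k(f)=\rho_k(f)$ for all $k$. Then $\lambda_k(\nu)=\chi_k-\chi_{k-1}$ for every ergodic $\nu$ and $1\le k\le d$. Moreover, $TM$ has a dominated splitting with one H\"older bundle for each distinct exponent.
\end{proposition}

\begin{proof}
We claim that the SRB measure $m$ is $k$-maximizing for every $k$. Suppose instead that $s_k(m)<\chi_k$. For large $N$ the continuous function $\psi=\frac1N\log\|\Lambda^kDf^N\|$ has $\int\psi\,dm<\chi_k$; choose $t$ strictly between these two numbers. Cut an orbit into blocks of length $N$ in each of the $N$ possible ways and average. This gives
\[
\log\|\Lambda^kDf^n\|\le S_n\psi+C.
\]
Use this bound where $S_n\psi<nt$, and use \eqref{eqn:uniform} with $\eps=\kappa/2$ together with \eqref{eqn:deviations} elsewhere. We obtain
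\[
\int\|\Lambda^kDf^n\|\,d\!\vol\le Ce^{nt}+Ce^{n(\chi_k-\kappa/2)}.
\]
By \eqref{eqn:cohomology} this forces $\rho_k<\chi_k$, a contradiction. So $\chi_k=s_k(m)$ for all $k$, and $\mc M_k=M$ because $m$ has full support.

Call $k$ a \emph{vertex} if $k\in\{0,d\}$ or $\lambda_k(m)>\lambda_{k+1}(m)$. At a vertex with $0<k<d$ we have $\chi_{k-1}+\chi_{k+1}<2\chi_k$. Theorem \ref{thm:cocycle} then gives a dominated splitting of index $k$ over $M$, and shows that $s_k(\nu)=\chi_k$ for all $\nu$. The last conclusion also holds for $k=d$: apply the theorem to the direct sum of $Df$ and a sufficiently strong constant contraction of $\R$.

For each $\nu$, the function $k\mapsto s_k(\nu)$ is concave, lies below $k\mapsto\chi_k$, and agrees with it at the vertices. The latter function is affine between consecutive vertices, so the two are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:homology}]
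By Yomdin's theorem, $\htop(f)\ge\max_k\rho_k=\max_k\chi_k$. So $f$ is Anosov by Theorem \ref{thm:entropy}, and it is transitive because it preserves volume. Now apply Proposition \ref{prop:constant}.
\end{proof}

\subsection{Rigidity of Anosov automorphisms}

So far we know only the moduli of the periodic eigenvalues. To find their arguments we use cohomology once more, through the following lemma. Its proof adapts the transfer operator argument for compact group extensions \cite[Ch.~8]{PP}.

\begin{lemma}\label{lem:eigenvalue}
Let $f$ be a $C^2$ Anosov diffeomorphism of $\TT^d$ with measure of maximal entropy $m$. Let $B$ be a H\"older cocycle on a bundle $\mc E$ over $f$, all of whose periodic exponents are zero. Suppose that there are H\"older sections $s$ of $\mc E\otimes\C$ and $t$ of its dual such that
\[
c_n:=\int t(f^nx)\,B^n(x)\,s(x)\,dm(x)=\zeta^n+O(\theta^n),
\]
where $|\zeta|=1$ and $\theta<1$. Then $\zeta^n$ is an eigenvalue of $B^n(p)$ whenever $f^n(p)=p$.
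\end{lemma}

\begin{proof}
Use a Markov partition to lift everything to a subshift of finite type $(\Sigma,\sigma)$. The coding is H\"older and is an isomorphism from a Markov measure to $m$; we denote that measure by $m$ too. By Theorem \ref{thm:KS}(1), there is a H\"older frame over $\Sigma$ in which $B$ is block upper triangular with orthogonal diagonal blocks. In particular, $\|B^{\pm n}\|$ grows at most polynomially.

We may assume that $B$ depends only on the nonnegative coordinates. To see this, let $\bar x$ have the same nonnegative coordinates as $x$ and a past determined by $x_0$. The limit $\Gamma(x)=\lim_nB^n(\bar x)^{-1}B^n(x)$ exists, is H\"older, and has the same block form as $B$. The cocycle $\Gamma(\sigma x)B(x)\Gamma(x)^{-1}$ depends only on $x_0,x_1,\dots$, and we use $\Gamma$ as a change of frame.

On H\"older vector valued functions on the one-sided shift, consider the operator
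\[
\mc Lw(x)=\sum_{\sigma y=x}g(y)B(y)w(y).
\]
Here $g>0$ is the normalized weight of $m$, so $\sum_{\sigma y=x}g(y)=1$. The operator $\mc L$ is block triangular. Each diagonal block has unitary weights, so by the Lasota--Yorke inequality it has spectral radius at most $1$ and essential spectral radius less than $1$.

We claim that $\zeta$ is in the spectrum of $\mc L$. In what follows we increase $\theta<1$ as needed. Write $t=\sum_{j\ge0}t_j$, where $t_j$ depends only on the coordinates of index at least $-j$ and $\|t_j\|_\infty\le C\theta^j$. Then $\tilde t_j=(t_j\circ\sigma^j)B^j$ depends only on the nonnegative coordinates, and $\|\tilde t_j\|_\infty\le C\theta^j$. Let $w$ be the conditional expectation of $s$ given the nonnegative coordinates, which is H\"older because $m$ is Markov. We have
\[
c_n=\sum_{j=0}^n\int\tilde t_j\,\mc L^{n-j}w\,dm+O(\theta^n).
\]
So for $|z|>1$,
\[
\sum_{n\ge0}c_nz^{-n}=\sum_{j\ge0}z^{-j}\int\tilde t_j\,(1-z^{-1}\mc L)^{-1}w\,dm+H(z),
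\]
where $H$ is holomorphic on $|z|>\theta$. By hypothesis the left side has a pole at $\zeta$. If $\zeta$ were not in the spectrum of $\mc L$, the right side would be holomorphic near $\zeta$. This proves the claim.

It follows that $\zeta$ is an eigenvalue of one of the diagonal blocks of $\mc L$. Let $U$ be the corresponding orthogonal block of $B$, and let $e$ be an eigenfunction, so that
\[
\sum_{\sigma y=x}g(y)U(y)e(y)=\zeta e(x).
\]
At a point $x$ where $|e|$ is largest, strict convexity of the norm gives $U(y)e(y)=\zeta e(x)$ for every preimage $y$. The iterated preimages of $x$ are dense. So we may normalize $|e|\equiv1$, and $Ue=\zeta\,e\circ\sigma$ everywhere.

Return to the torus and regard $U$ as the isometric cocycle on one of the complexified quotients of the flag. Then $e$ is a measurable unit section with $Ue=\zeta\,e\circ f$. The complex line spanned by $(e,1)$ is a measurable invariant subbundle for $U\oplus\zeta$. By Theorem \ref{thm:KS}(2), $e$ agrees almost everywhere with a continuous unit section. That section satisfies the same equation everywhere, so $U^n(p)e(p)=\zeta^ne(p)$ when $f^n(p)=p$.
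\end{proof}

\begin{proposition}\label{prop:periodic_data}
Let $L$ be a totally irreducible Anosov automorphism of $\TT^d$. Let $f$ be a $C^2$ Anosov diffeomorphism homotopic to $L$ with $\chi_k(f)=\chi_k(L)$ for all $k$. Then $f$ has the same periodic data as $L$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:constant}, all ergodic measures have the exponents of $L$. Moreover, there is a H\"older dominated splitting $E_1\oplus\cdots\oplus E_q$, ordered by decreasing exponent, that corresponds to the splitting $E_1^L\oplus\cdots\oplus E_q^L$ of $\R^d$ by moduli of eigenvalues. By the Liv\v{s}ic theorem, $\log|\det Df|$ is a coboundary and the logarithm of the unstable Jacobian is cohomologous to a constant. So the measure of maximal entropy $m$ is a volume with positive H\"older density.

Let $f^n(p)=p$. We show by induction on $i$ that $D_pf^n|_{E_i}$ and $L^n|_{E_i^L}$ have the same eigenvalues. Since the eigenvalues of $L^n$ are distinct, this proves the proposition.

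Let $F=E_1\oplus\cdots\oplus E_{i-1}$ and $k=\dim F+1$. Let $\delta$ be the determinant of $L$ on $E_1^L\oplus\cdots\oplus E_{i-1}^L$. By induction, $\det(D_pf^n|_F)=\delta^n$. The subbundle
\[
\mc E=\Lambda^{k-1}F\wedge E_i\subset\Lambda^kT\TT^d
\]
is invariant, and the cocycle $B=e^{-\chi_k}\Lambda^kDf|_{\mc E}$ has only zero exponents. The splitting provides an invariant H\"older complement to $\mc E$, on which $e^{-n\chi_k}\Lambda^kDf^n$ decays exponentially and uniformly.

Let $\omega$ be an eigenvalue of $L|_{E_i^L}$. Then $\delta\omega=\zeta e^{\chi_k}$ with $|\zeta|=1$, and this number is an eigenvalue of $\Lambda^kL$. Choose an eigenvector $v\in\Lambda^k\C^d$ for it, and a linear functional $\xi$ with $\xi(v)=1$. The cohomology class of a closed form on the torus is given by the averages of its coefficients, so
\[
\int_{\TT^d}\Lambda^kD_xf^n\,dx=\Lambda^kL^n.
\]
Let $s$ be the component of $v$ in $\mc E\otimes\C$, divided by the density of $m$, and let $t$ be the restriction of $\xi$. Applying the last identity to $v$ and pairing with $\xi$, we get
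\[
\int t(f^nx)B^n(x)s(x)\,dm=\zeta^n+O(\theta^n)\quad\text{as }n\to\infty,
\]
for some $\theta<1$. By Lemma \ref{lem:eigenvalue}, at our periodic point $(\delta\omega)^n$ is an eigenvalue of $\Lambda^kD_pf^n|_{\mc E}$. Hence $\omega^n$ is an eigenvalue of $D_pf^n|_{E_i}$. The numbers $\omega^n$ are distinct and there are $\dim E_i$ of them, which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torus}]
Let $u$ be the unstable dimension of $L$. Then $\chi_k(L)<\chi_u(L)=\htop(L)$ for $k\ne u$. By Franks' theorem \cite{Franks}, which requires only that $f$ be homotopic to $L$, there is a continuous surjection $\pi\colon\TT^d\to\TT^d$ with $\pi\circ f=L\circ\pi$. Lift Haar measure to an $f$-invariant measure. The lift has entropy at least $\htop(L)=\chi_u(f)$, and hence so does one of its ergodic components.

By Proposition \ref{prop:anosov}, $f$ is Anosov. Since $\rho_k(f)=\chi_k(L)$, Proposition \ref{prop:constant} shows that all ergodic measures have the exponents of $L$. If $L$ is totally irreducible, we conclude by Proposition \ref{prop:periodic_data} and Theorem \ref{thm:wang}.
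\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:inequality}]
By \cite[Thm.~1.3]{Kalinin}, the hypothesis gives $\chi_k(f)\le\chi_k(L)$ for all $k$. The opposite inequality is \eqref{eqn:cohomology}. Now apply Proposition \ref{prop:periodic_data} and Theorem \ref{thm:wang}.
\end{proof}

\subsection{Periodic data do not imply hyperbolicity}

\begin{proof}[Proof of Proposition \ref{prop:example}]
Let $L$ be the companion matrix of $x^4+x+1$. This polynomial has Galois group $S_4$ and no real root, and its roots have moduli approximately $1.18$ and $0.84$. The field generated by a root has no intermediate subfield. Hence $L$ is a totally irreducible Anosov automorphism, and no power of $L$ has a real eigenvalue. It follows that the map $\hat L(v)=Lv/|Lv|$ of the unit sphere $S^3$ has no periodic point.

Replace the point $0\in\TT^4$ by a boundary sphere, using polar coordinates $(v,r)$ with $r\ge0$. Then $L$ extends smoothly by the formula $(v,r)\mapsto(\hat Lv,|Lv|r)$. Glue in the closed unit ball, with polar coordinates $(v,s)$, using $r=s-1$ as a collar coordinate. The resulting manifold is diffeomorphic to $\TT^4$.

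Choose a smooth family of increasing diffeomorphisms $g_v$ of $[0,1]$ such that $g_v(s)=|Lv|s$ for $s$ near $0$, and $g_v(s)=1+|Lv|(s-1)$ for $s$ near $1$. Define $f$ to be $L$ outside the ball and $(v,s)\mapsto(\hat Lv,g_v(s))$ on the ball. This is a $C^\infty$ diffeomorphism. Collapsing the ball is a homotopy equivalence that semiconjugates $f$ to $L$, so $f$ is homotopic to $L$.

Outside the closed ball, $f$ is smoothly conjugate to $L$ on $\TT^4\setminus\{0\}$. On the closed ball with its center removed, $f$ factors onto $\hat L$ and so has no periodic point. At the center, $f$ has a fixed point with derivative $L$. Thus $f$ has the same periodic data as $L$. But the ball is invariant, so $f$ is not transitive and cannot be Anosov.
\end{proof}

\section{Remaining Questions}

Our results compare a diffeomorphism with a linear model. They do not address whether two nonlinear Anosov diffeomorphisms with the same periodic data are smoothly conjugate. We end with three questions that are closer to the methods used here.

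The closing argument in Lemma \ref{lem:closing} needs exponents that are bounded away from zero, so it says nothing about automorphisms with eigenvalues on the unit circle.

\begin{quest}
Let $L$ be an ergodic automorphism of $\TT^d$ that is not Anosov. If a volume preserving diffeomorphism $f$ is homotopic to $L$ and $\chi_k(f)=\chi_k(L)$ for all $k$, must $f$ be partially hyperbolic?
\end{quest}

The example in Proposition \ref{prop:example} is only semiconjugate to $L$, which suggests the following.

\begin{quest}
Suppose that a $C^\infty$ diffeomorphism is topologically conjugate to an Anosov automorphism and has the same periodic data. Is it Anosov?
\end{quest}

Finally, one may try to replace the maximum in the definition of $\chi_k$ by an average. A positive answer to the last question would be a global form of the theorems of \cite{SY,GKS}.

\begin{quest}
Let $f$ be a volume preserving $C^\infty$ Anosov diffeomorphism of $\TT^d$ with totally irreducible linear part. Suppose that for each $k$ the growth rate of $\int\|\Lambda^kDf^n\|\,d\!\vol$ equals $s_k(\vol)$. Is $f$ smoothly conjugate to its linear part?
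\end{quest}

\end{document}
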